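# The sharp Hardy–Rellich–Sobolev inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the best constant and all optimizers in the Sobolev inequality $\|\Delta u\|_2^2\ge K\|\nabla u\|_{2d/(d-2)}^2$ on $\mathbb R^d$, for every $d\ge4$. For $d\ge5$ we do the same after subtracting $\mu\int|\nabla u|^2|x|^{-2}$ from the left side, for every $\mu$ between $0$ and the Hardy–Rellich constant $d^2/4$. The optimizers are radial if $d\ge5$, and are Möbius images of radial functions if $d=4$. If $d=3$, or if $d=4$ and $\mu>0$, radial functions are not optimal. The main tool is a mass transport argument with a matrix weight adapted to the direction of $\nabla u$.

## 1. Introduction

Throughout, $d\ge3$ and
$$q=\frac{2d}{d-2},\qquad \alpha=\frac d{d-2},\qquad m=d-1 .$$
Let $\dot H^1=\{f\in L^q(\mathbb R^d):\nabla f\in L^2\}$. Let $\mathcal D$ be the space of real $u\in H^2_{\rm loc}$ with $\nabla u\in\dot H^1$, modulo constants, normed by $\|D^2u\|_2=\|\Delta u\|_2$. The space $C_c^\infty(\mathbb R^d)$ is dense in $\mathcal D$, and so is $C_c^\infty(\mathbb R^d\setminus\{0\})$ if $d\ge4$. Put
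$$Q_\mu(u)=\int|\Delta u|^2-\mu\int\frac{|\nabla u|^2}{|x|^2},\qquad S_d=\frac{d(d-2)}4|\mathbb S^d|^{2/d},\qquad K_d=\alpha^{2-2/d}S_d .$$

### Previous results

At first order the theory is classical. Aubin [1] and Talenti [19] proved that $\|\nabla f\|_2^2\ge S_d\|f\|_q^2$, with equality exactly for $f=C(1+b|x-x_0|^2)^{-(d-2)/2}$. The sharp version with a Hardy term is also known [21].

The Hardy–Rellich inequality says that $Q_\mu\ge0$ if and only if $\mu\le C(d)$. Tertikas and Zographopoulos [22] found $C(d)=d^2/4$ for $d\ge5$. Beckner [3] and Ghoussoub–Moradifam [13] found $C(4)=3$ and $C(3)=25/36$; see also [7]. Cassano, Cossetti and Fanelli [6] obtained the sharp constants under angular and magnetic perturbations. Sharp $L^2$ Caffarelli–Kohn–Nirenberg inequalities for gradients are in [8, 11]. All these results involve only quadratic integrals, which decouple in spherical harmonics.

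Much less is known when the right side is the critical norm $\|\nabla u\|_q$. Sobolev remainder terms with unspecified constants appear in [22], and related interpolation inequalities in [10]. For $\mu=0$, existence of optimizers follows from Lions's concentration–compactness method [16], and I believe the question of their symmetry also goes back to him. The scalar Sobolev inequality and radial test functions show that the best constant lies in $[S_d,K_d]$. To my knowledge its value was not known in any dimension.

The obstacle is that symmetrization does not apply. It works for $\|u\|_{2d/(d-4)}$ [15] and for the recent inequality between $Q$-curvature and scalar curvature [12]. But Talenti's comparison theorem [20] controls $\|\nabla u\|_s$ only for $s\le2$, and the symmetrization of gradient fields in [14] decreases $\|\nabla u\|_q$.

### New results

**Theorem 1.** *Let $d\ge3$, $0\le\mu<d^2/4$ and $\sigma=\sqrt{1-4\mu/d^2}$. The inequality*
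$$\int_{\mathbb R^d}|\Delta u|^2-\mu\int_{\mathbb R^d}\frac{|\nabla u|^2}{|x|^2}\ \ge\ \sigma^{2-2/d}K_d\Big(\int_{\mathbb R^d}|\nabla u|^{q}\Big)^{2/q}\tag{1}$$
*holds for radial $u\in\mathcal D$, with equality exactly when*
$$\nabla u=\frac{C\,|x|^{-(1-\sigma)d/2}\,x}{(1+b|x|^{q\sigma})^{(d-2)/2}},\qquad C\in\mathbb R,\ b>0.\tag{2}$$
*For general $u\in\mathcal D$ the following is true.*

**(a)** *If $d\ge5$, then (1) holds for all $u$ and all such $\mu$. Equality holds only for the functions (2) and, when $\mu=0$, their translates.*

**(b)** *If $d=4$ and $\mu=0$, then (1) holds for all $u$, with $K_4=16\pi/\sqrt3$. Up to additive constants, equality holds exactly for*
$$u=C\arctan\big(b|x-x_0|^2\big)\quad\text{and}\quad u=C\arctan\Big(b\,\frac{|x-x_0|^2}{|x-x_1|^2}\Big).$$

**(c)** *In all remaining cases ($d=3$, or $d=4$ and $\mu>0$), inequality (1) fails for some $u\in\mathcal D$.*

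Letting $\mu\uparrow d^2/4$ in (a) recovers the sharp Hardy–Rellich inequality. The theorem decides in every case whether radial functions are optimal. I do not determine the best constant in case (c).

One motivation for Hardy–Rellich inequalities in [6] is to control second order perturbations of $\Delta^2$ and first order perturbations of $\Delta$. In cases (a) and (b), Hölder's inequality now gives
$$\Delta^2+\operatorname{div}\big((\mu|x|^{-2}+U)\nabla\big)\ge0\quad\text{if }\|U\|_{d/2}\le\sigma^{2-2/d}K_d,$$
$$\|X\cdot\nabla u\|_2\le K_d^{-1/2}\|X\|_d\|\Delta u\|_2 .$$
Both constants are optimal: take $U$ proportional to $|\nabla u|^{q-2}$ and $X=|\nabla u|^{q/2-2}\nabla u$, with $u$ as in (2).

Part (a) comes from an inequality for arbitrary vector fields. Write $|\operatorname{curl}V|^2=\sum_{i<j}(\partial_iV_j-\partial_jV_i)^2$.

**Theorem 2.** *Let $d\ge5$ and $\Gamma=43/10$. For all $V\in\dot H^1(\mathbb R^d;\mathbb R^d)$,*
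$$\int|DV|^2+\Gamma\int|\operatorname{curl}V|^2\ \ge\ K_d\|V\|_q^2 .$$

The constant $K_d$ is sharp, by (2). Without the curl term the best constant is only $S_d$.

The proof builds on the transport method of Cordero-Erausquin, Nazaret and Villani [9]. The idea of pairing the transport map with a positive matrix field is due to Serre [18]. The new point is a matrix field, built from $V$, whose divergence involves only the trace-free part of $DV$. Dimension four needs a separate argument on the level sets of $u$.

## 2. Cylindrical coordinates and radial functions

Write $x=e^t\omega$ with $(t,\omega)\in\mathcal C=\mathbb R\times\mathbb S^m$. The *profile* of a scalar or vector function $V$ is $W=|x|^{(d-2)/2}V$, viewed on $\mathcal C$. Then $\|V\|_q=\|W\|_{L^q(\mathcal C)}$, $\int|V|^2|x|^{-2}=\int_{\mathcal C}|W|^2$, and
$$\int|DV|^2=\int_{\mathcal C}|W_t|^2+|\nabla_\omega W|^2+\tfrac{(d-2)^2}4|W|^2 .$$
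Applying the Sobolev inequality to the scalar profile $\phi(t/\tau,\omega)$, where $\tau>0$, gives
$$\tau^{2-2/d}S_d\|\phi\|_q^2\le\int_{\mathcal C}\phi_t^2+\tau^2|\nabla_\omega\phi|^2+\tau^2\tfrac{(d-2)^2}4\phi^2 .\tag{3}$$
For $\phi=\phi(t)$, equality holds exactly when $\phi=C\cosh^{-(d-2)/2}(\tau(t-t_0))$.

Now consider vector profiles $W=a\,\omega+\nabla_\omega c$, with $a,c$ scalar. Expand $a=\sum a_j(t)Y_j$ and $c=\sum c_j(t)Y_j$ in real orthonormal spherical harmonics with eigenvalues $\lambda_j$. Each nonzero $\lambda_j$ is at least $m$. Direct differentiation and Bochner's formula give
$$|\nabla_\omega W|^2=|\nabla_\omega(a-c)|^2+|\nabla^2_\omega c+aI|^2,\qquad \int_{\mathbb S^m}|\nabla_\omega^2c|^2=\sum\lambda_j(\lambda_j-m+1)c_j^2 .$$
Since $(d-2)^2/4+m=d^2/4$, it follows that
$$\int|DV|^2=\int_{\mathcal C}\Big(|W_t|^2+\frac{d^2}4|W|^2\Big)+R(a,c),\tag{4}$$
where
$$R(a,c)=\sum_j\lambda_j\int_{\mathbb R}\big[a_j^2-4a_jc_j+(\lambda_j-2m+2)c_j^2\big]dt .$$
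Let $\gamma=(d-4)/2$. The one-form dual to $V$ is $d(e^{-\gamma t}c)+e^{-\gamma t}(a-c_t+\gamma c)\,dt$. Hence
$$\int|\operatorname{curl}V|^2=\int_{\mathcal C}|\nabla_\omega(a-c_t+\gamma c)|^2 .\tag{5}$$
A gradient $V=\nabla u$ corresponds to $c=|x|^\gamma u$ and $a=c_t-\gamma c$.

If $u$ is radial, then $W=a(t)\omega$ and $Q_\mu(u)=\int_{\mathcal C}a_t^2+\frac{\sigma^2d^2}4a^2$. Inequality (3) with $\tau=\alpha\sigma$, together with its equality case, proves the radial statement of Theorem 1.

## 3. The transport inequality

Let $V\in\dot H^1(\mathbb R^d;\mathbb R^d)$ and $\rho=|V|$. Where $\rho>0$, put $\nu=V/\rho$ and $P=I-\nu\otimes\nu$. Decompose
$$DV=(\partial_jV_i)_{ij}=B+Z+\tfrac1d(\operatorname{div}V)I,$$
with $B$ symmetric and trace-free and $Z$ antisymmetric. Define
$$Y=\frac dm(\nu\cdot B\nu)\,\nu+\Big(\alpha-\frac1m\Big)PB\nu-\Big(\alpha+\frac1m\Big)Z\nu\tag{6}$$
where $\rho>0$, and $Y=0$ elsewhere.

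**Lemma 3.** *For every $d\ge3$, $\ \int|Y|^2\ge K_d\|V\|_q^2$.*

*Proof.* We have $|Y|\le C|DV|$, and $DV=0$ a.e. on $\{V=0\}$. So if $V_n\to V$ in $\dot H^1$ and a.e., the corresponding fields $Y_n$ converge to $Y$ in $L^2$. We may therefore assume $V\in C_c^\infty$ and $\|V\|_q=1$.

Put $\beta=\alpha+1=q(1-1/d)$, and note that $\alpha-1=\beta/m$. Consider
$$M=\rho^\beta(\nu\otimes\nu+\alpha P)=\alpha\rho^\beta I-\frac\beta m\rho^{\beta-2}V\otimes V .$$
This matrix field is $C^1$, compactly supported and positive semidefinite, and $(\det M)^{1/d}=\alpha^{m/d}\rho^\beta$. Using $\nabla\rho=(DV)^T\nu$, we find
$$\operatorname{div}M=\beta\rho^{\alpha}\Big\{\alpha(DV)^T\nu-\frac1m\Big[(\beta-2)(\nu\cdot DV\nu)\nu+(\operatorname{div}V)\nu+DV\nu\Big]\Big\}.$$
The $\nu$-component of the braces is
$$\alpha\Big(1-\frac1m\Big)\nu\cdot DV\nu-\frac1m\operatorname{div}V=\frac dm\,\nu\cdot B\nu .$$
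The orthogonal component is $\alpha(PB\nu-Z\nu)-\frac1m(PB\nu+Z\nu)$. Thus
$$\operatorname{div}M=\beta\rho^{q/2}\,Y.\tag{7}$$

Let $G$ be a compactly supported probability density. We use the theorems of Brenier and McCann [23, Chapters 2 and 4]. They give a Lipschitz convex function $\psi$ on $\mathbb R^d$ whose gradient pushes $\rho^qdx$ to $G\,dy$, and
$$\rho^q=G(\nabla\psi)\det D^2\psi\quad\text{a.e. on }\{\rho>0\}.$$
Here $D^2\psi$ is the absolutely continuous part of the distributional Hessian. The singular part is a positive semidefinite matrix measure.

The arithmetic–geometric mean inequality, integration by parts, (7) and the Cauchy–Schwarz inequality give
$$\begin{aligned}
d\,\alpha^{m/d}\int G^{1-1/d}&=d\int(\det M\,\det D^2\psi)^{1/d}\le\int\operatorname{tr}(MD^2\psi)\\
&\le-\int\operatorname{div}M\cdot\nabla\psi\le\beta\|Y\|_2\Big(\int|y|^2G\Big)^{1/2}.
\end{aligned}$$
By truncation, the resulting inequality also holds for the probability density $G=2^d|\mathbb S^d|^{-1}(1+|y|^2)^{-d}$. For this density, $\int|y|^2G=\alpha$ and $\int G^{1-1/d}=\frac12|\mathbb S^d|^{1/d}(1+\alpha)$. Therefore
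$$\|Y\|_2^2\ge\alpha^{2m/d}\,\frac{d^2}{4\alpha}\,|\mathbb S^d|^{2/d}=K_d .\qquad\square$$

*Proof of Theorem 2.* Let $B^\circ$ be the trace-free part of $PBP$, regarded as an operator on $\nu^\perp$. Since $B$ is trace-free,
$$\frac dm|B|^2=\Big(\frac dm\,\nu\cdot B\nu\Big)^2+\frac{2d}m|PB\nu|^2+\frac dm|B^\circ|^2 .\tag{8}$$
Also $|\operatorname{curl}V|^2=2|Z|^2\ge4|Z\nu|^2$. Set
$$\theta=\frac m{2d}\Big(\alpha-\frac1m\Big)^2=\frac12+\Big(\frac1{d-2}-\frac1{2d}\Big)+\frac d{2m(d-2)^2}.$$
This number decreases with $d$ and equals $289/360<1$ for $d=5$. Apply $|\xi+\eta|^2\le|\xi|^2/\theta+|\eta|^2/(1-\theta)$ to the last two terms of (6). By (8),
$$|Y|^2\le\frac dm|B|^2+\frac{(\alpha+1/m)^2}{4(1-\theta)}|\operatorname{curl}V|^2 .$$
The identity $\int|DV|^2=\int(\operatorname{div}V)^2+|\operatorname{curl}V|^2$ implies
$$\frac dm\int|B|^2=\int(\operatorname{div}V)^2+\frac d{2m}\int|\operatorname{curl}V|^2.\tag{9}$$
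Hence
$$\int|Y|^2\le\int|DV|^2+\Big(\frac d{2m}-1+\frac{(\alpha+1/m)^2}{4(1-\theta)}\Big)\int|\operatorname{curl}V|^2 .$$
The coefficient in parentheses decreases with $d$ and equals $304/71<\Gamma$ for $d=5$. Lemma 3 finishes the proof. $\square$

Taking $V=\nabla u$ proves (1) for $d\ge5$ and $\mu=0$.

## 4. Optimizers for $\mu=0$

We first record a standard regularity argument.

**Lemma 4.** *Let $d\ge4$, and let $u$ minimize $\|\Delta u\|_2/\|\nabla u\|_q$ over nonconstant $u\in\mathcal D$. Then $u\in C^2$, and $u$ is smooth where $\nabla u\ne0$. If $d=4$, then $u$ is real analytic and has a finite limit at infinity.*

*Proof.* Put $V=\nabla u$. After multiplying $u$ by a constant, the Euler–Lagrange equation is
$$\Delta^2u+\operatorname{div}(|V|^{q-2}V)=0.\tag{10}$$
Equivalently, $V=\mathcal T(|V|^{q-2}V)$, where $\mathcal T$ is the Fourier multiplier $\xi\otimes\xi/|\xi|^4$. This operator maps $L^p$ to $L^s$ when $1<p<d/2$ and $1/s=1/p-2/d$.

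Fix $s\in(\alpha,\infty)$. Let $E=\{|x|\le L,\ |V|\le L\}$ and $U=|V|^{q-2}1_{E^c}$. For large $L$, the norm $\|U\|_{d/2}$ is so small that
$$X\mapsto\mathcal T(UX)+\mathcal T(1_E|V|^{q-2}V)$$
is a contraction both on $L^q$ and on $L^q\cap L^s$. Its fixed point in $L^q$ is $V$, so $V\in L^s$.

Calderón–Zygmund estimates now give $V\in W^{2,s}$ for all large $s$. Thus $V$ is bounded, with Hölder continuous derivatives. Schauder estimates for (10) give smoothness where $V\neq0$.

If $d=4$, the nonlinearity is polynomial, so $u$ is smooth everywhere, hence analytic [17]. Also $V\in L^3\cap L^\infty$. So $u$ minus a constant is a Lipschitz function in $L^{12}$, and it tends to zero at infinity. $\square$

Let $d\ge5$, and let a nonconstant $u$ give equality in (1) with $\mu=0$. Put $V=\nabla u$ and $\Omega=\{V\neq0\}$.

*The set $\Omega$ is connected.* Let $\Omega_1$ be a component. The field $V_1=1_{\Omega_1}V$ is locally Lipschitz, and its derivative $1_{\Omega_1}DV$ is symmetric. So $V_1$ and $V_2=V-V_1$ are gradients of elements of $\mathcal D$. Applying (1) to each gives
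$$\big(\|V_1\|_q^q+\|V_2\|_q^q\big)^{2/q}\ge\|V_1\|_q^2+\|V_2\|_q^2 .$$
Since $q>2$, this forces $V_2=0$.

*The function $u$ is radial about some point.* Here $Z=0$, so by (6) and (8),
$$\frac dm|B|^2-|Y|^2=\frac{2d}m(1-\theta)|PB\nu|^2+\frac dm|B^\circ|^2 .$$
By (9) and Lemma 3, equality in (1) forces $PB\nu=0$ and $B^\circ=0$ in $\Omega$. Since $D\nu=\rho^{-1}PD^2u$, we get $\partial_j\nu_i=hP_{ij}$ for a smooth function $h$ on $\Omega$. The symmetry of $\partial_k\partial_j\nu_i$ in $j,k$ reads
$$(\partial_kh+h^2\nu_k)P_{ij}=(\partial_jh+h^2\nu_j)P_{ik}.$$
As $P$ has rank at least two, $\nabla h=-h^2\nu$. By connectedness, $h$ vanishes either everywhere or nowhere in $\Omega$.

In the first case $\nu$ is constant and $u$ depends on one Cartesian variable. This contradicts $0\ne\nabla u\in L^q$. In the second case $x-\nu/h$ has zero derivative, so it equals a constant $x_0$. Then $\nabla u$ is parallel to $x-x_0$ throughout $\mathbb R^d$, and $u$ is radial about $x_0$. By Section 2, $u$ is a translate of (2).

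## 5. The Hardy term

Let $d\ge5$ and $0<\sigma<1$, and write $K=\sigma^{2-2/d}K_d$. For scalar functions a Hardy term is removed by stretching the variable $t$, as in (3). Stretching a gradient field creates curl, and Theorem 2 lets us pay for it.

Let $u\in C_c^\infty(\mathbb R^d\setminus\{0\})$, and let $W=a\omega+\nabla_\omega c$ be the profile of $\nabla u$, so that $a=c_t-\gamma c$. Put $N(X)=\int_{\mathcal C}|X_t|^2+\frac{\sigma^2d^2}4|X|^2$. By (4),
$$Q_\mu(u)=N(a\omega)+N(\nabla_\omega c)+R(a,c).$$
Choose
$$\varepsilon=\min\Big\{1-\sigma,\ \frac{1-\sigma^2}{31\sigma^2}\Big\}>0,\qquad k=1-\varepsilon\in[\sigma,1).$$
In particular $\sigma^2(1+31\varepsilon)\le1$. The triangle inequality in $L^{q/2}$ gives
$$\|W\|_q^2\le\|a\omega+k\nabla_\omega c\|_q^2+(1-k^2)\|\nabla_\omega c\|_q^2 .$$

For the first term, apply Theorem 2 to the field with profile $(a\omega+k\nabla_\omega c)(t/\sigma,\omega)$. By (4) and (5),
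$$\begin{aligned}
K\|a\omega+k\nabla_\omega c\|_q^2\le{}& N(a\omega)+k^2N(\nabla_\omega c)+\sigma^2R(a,kc)\\
&+\Gamma\int_{\mathcal C}\big|\nabla_\omega\big((\sigma-k)c_t-\sigma\gamma\varepsilon c\big)\big|^2 .
\end{aligned}$$
For the second term, apply (3) with $\tau=\alpha\sigma$ to $\phi=|\nabla_\omega c|$. Since $|\phi_t|\le|\nabla_\omega c_t|$ and $|\nabla_\omega\phi|\le|\nabla_\omega^2c|$,
$$K\|\nabla_\omega c\|_q^2\le N(\nabla_\omega c)+\alpha^2\sigma^2\sum_j\lambda_j(\lambda_j-m+1)\int c_j^2 .$$

When we combine these estimates, the terms $N$ cancel. Using $\int a_j^2=\int (c_j'^2+\gamma^2c_j^2)$, $\int a_jc_j=-\gamma\int c_j^2$ and $m=2\gamma+3$, we obtain
$$Q_\mu(u)-K\|\nabla u\|_q^2\ge\sum_j\lambda_j\int\big(\kappa\,c_j'^2+\Theta(\lambda_j)\,c_j^2\big)dt,\tag{11}$$
where $\kappa=1-\sigma^2-\Gamma(k-\sigma)^2$ and
$$\begin{aligned}
\Theta(\lambda)=\gamma^2+\lambda-4-\sigma^2\big[&\gamma^2+4k\gamma+k^2(\lambda-2m+2)\\
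&+\Gamma\gamma^2\varepsilon^2+\alpha^2(1-k^2)(\lambda-m+1)\big].
\end{aligned}$$

**Claim 1: $\Theta(\lambda)\ge\Theta(m)>0$ for $\lambda\ge m$.** Since $\alpha\le5/3$, the slope of the affine function $\Theta$ is
$$1-\sigma^2\big[1+(\alpha^2-1)(1-k^2)\big]\ge1-\sigma^2\big(1+\tfrac{32}9\varepsilon\big)\ge0 .$$
Put $r_0=\gamma^2+d-5$, so that $r_0\ge\gamma^2\ge\frac14$. Then
$$\Theta(m)=r_0-\sigma^2\big[r_0+(1+\alpha^2)(1-k^2)+(\Gamma\gamma^2-2\gamma)\varepsilon^2\big].$$
Both $1+\alpha^2$ and $\Gamma\gamma^2$ are at most $\frac{136}9r_0$, and $1-k^2+\varepsilon^2=2\varepsilon$. Hence
$$\Theta(m)\ge r_0\big[1-\sigma^2\big(1+\tfrac{272}9\varepsilon\big)\big]>0,$$
because $272/9<31$.

**Claim 2: $\kappa\ge0$.** This is clear if $k=\sigma$. Otherwise
$$0<k-\sigma=\frac{32}{31}-\sigma-\frac1{31\sigma^2},$$
and we consider three ranges.

- Let $\sigma\le1/\sqrt5$. The arithmetic–geometric mean inequality gives $k-\sigma\le\frac{32}{31}-3\cdot124^{-1/3}<0.431$. Since $\Gamma\cdot0.431^2<\frac45$, we get $\kappa>0$.
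- Let $1/\sqrt5\le\sigma\le2/3$. The tangent line bound $\sigma^{-2}\ge12-16\sigma$ gives $k-\sigma\le(20-15\sigma)/31$. The convex function $\sigma^2+\Gamma(20-15\sigma)^2/31^2$ is less than $0.991$ at the left endpoint and less than $0.892$ at the right one.
- Let $\sigma\ge2/3$. Then $\Gamma(k-\sigma)^2\le\Gamma(1-\sigma)^2\le1-\sigma^2$.

By (11) and the two claims,
$$Q_\mu(u)-K\|\nabla u\|_q^2\ \ge\ \Theta(m)\int\frac{|\nabla u|^2-|\partial_ru|^2}{|x|^2}.$$
By density this holds for all $u\in\mathcal D$. It proves (1) and shows that equality forces $u$ to be radial. This completes the proof of Theorem 1(a). $\square$

## 6. Dimension four

For $d=4$ we have $\theta=25/24>1$, so Section 3 does not give (1). Moreover $\int|\Delta u|^2$ and $\int|\nabla u|^4$ are both invariant under $u\mapsto u\circ\Phi$ for Möbius maps $\Phi$, so optimizers cannot all be radial. We argue on level sets instead.

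The next lemma is a case of the sharp $L^2$ Michael–Simon inequality, recently proved in all codimensions by Case and Mengesha [5]. For completeness we give a different short proof of this case, using the Alexandrov–Bakelman–Pucci method as in Brendle [4].

**Lemma 5.** *Let $\Sigma\subset\mathbb R^4$ be a closed smooth hypersurface with unit normal $\nu$, shape operator $A=D\nu$, and $h=\frac13\operatorname{tr}A$. For all $\phi\in C^\infty(\Sigma)$,*
$$\int_\Sigma|\nabla\phi|^2+\tfrac34h^2\phi^2\ \ge\ \tfrac34|\mathbb S^3|^{2/3}\Big(\int_\Sigma\phi^6\Big)^{1/3}.$$
*If equality holds for some $\phi>0$, then $\Sigma$ is connected.*

*Proof.* The cube root is strictly subadditive, so it suffices to prove the inequality for connected $\Sigma$. The quadratic form on the left is coercive, since $h\not\equiv0$.

Suppose the best constant is less than $S_3=\frac34|\mathbb S^3|^{2/3}$. Aubin's theorem [2] says that a coercive Sobolev quotient on a closed manifold has a smooth positive minimizer whenever its infimum is below the Euclidean constant. Normalize such a minimizer so that
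$$-\Delta\phi+\tfrac34h^2\phi=\tfrac34\phi^5 .$$
The best constant is then $\frac34(\int\phi^6)^{2/3}$. We reach a contradiction by showing that $\int\phi^6\ge|\mathbb S^3|$.

Put $w=\phi^{-2}$, $p=\frac13\Delta w$ and $L=(1+|\nabla w|^2)^{1/2}$. The equation becomes $L^2=2pw+h^2w^2$. It follows that $p+h^2w>0$ and $p^2+h^2L^2=(p+h^2w)^2$. Therefore
$$p+\sqrt{p^2+h^2L^2}=L^2/w.\tag{12}$$
We also need the identity
$$\int_{\mathbb R}\frac{(p+bz)_+^3}{(1+z^2)^{7/2}}\,dz=\frac2{15}\Big(p+\sqrt{p^2+b^2}\Big)^3,\qquad p,b\in\mathbb R.\tag{13}$$
It suffices to check it for $b=1$. Then both sides have fourth derivative $6(1+p^2)^{-7/2}$ in $p$, and both tend to $0$ as $p\to-\infty$.

Given $y\in\mathbb R^4$, let $x$ minimize $w(x)-x\cdot y$ on $\Sigma$. Then $y=\nabla w(x)+\tau\nu(x)$ for some $\tau$, and $\nabla^2w+\tau A\ge0$ at $x$. At such points the map $(x,\tau)\mapsto\nabla w+\tau\nu$ has Jacobian $\det(\nabla^2w+\tau A)\le(p+\tau h)_+^3$. The area formula, (13) and (12) give
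$$\frac2{15}|\mathbb S^3|=\int_{\mathbb R^4}\frac{dy}{(1+|y|^2)^{7/2}}\le\int_\Sigma\int_{\mathbb R}\frac{(p+\tau h)_+^3}{(L^2+\tau^2)^{7/2}}\,d\tau=\frac2{15}\int_\Sigma w^{-3}.$$
Since $w^{-3}=\phi^6$, this is the required bound. $\square$

### Proof of Theorem 1(b)

Let $u\in\mathcal D$ be smooth and nonconstant, and suppose that it tends to $0$ at infinity. This class is dense. By Lemma 4 it contains every optimizer, up to a constant. By Sard's theorem, $\Sigma_s=\{u=s\}$ is a closed smooth hypersurface, possibly empty, for a.e. $s$.

**The inequality.** On the set where $\rho=|\nabla u|>0$, let $\nu=\nabla u/\rho$. Let $A=hI+A^\circ$ be the shape operator of the level sets, with $A^\circ$ trace-free, and let $\nabla_T$ be the tangential gradient. Then
$$|D^2u|^2=(\partial_\nu\rho)^2+2|\nabla_T\rho|^2+3\rho^2h^2+\rho^2|A^\circ|^2,\qquad\Delta u=\partial_\nu\rho+3\rho h .$$
Put $\ell=\partial_\nu\rho+\rho h$. Since $\int|\Delta u|^2=\int\big(\frac23|D^2u|^2+\frac13|\Delta u|^2\big)$,
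$$\int|\Delta u|^2=\int_{\{\rho>0\}}\ell^2+\Big(\frac43|\nabla_T\rho|^2+4\rho^2h^2\Big)+\frac23\rho^2|A^\circ|^2 .\tag{14}$$

Define $F$ and $z$ by $F(s)=\int_{\Sigma_s}\rho^3=2\pi^2z(s)^3$, and recall that $|\mathbb S^3|=2\pi^2$. By the coarea formula, $\int F\,ds=\int\rho^4$. Lemma 5 with $\phi=\sqrt\rho$ gives
$$\int_{\Sigma_s}\frac1\rho\Big(\frac43|\nabla_T\rho|^2+4\rho^2h^2\Big)=\frac{16}3\int_{\Sigma_s}\Big(|\nabla_T\phi|^2+\frac34h^2\phi^2\Big)\ge2\pi^2\cdot4z(s).\tag{15}$$

Next, $\operatorname{div}(\rho^2\nabla u)=3\rho^2\ell$ is integrable and vanishes where $\rho=0$. For $\zeta\in C_c^\infty(\mathbb R)$,
$$\int\zeta'F\,ds=\int\nabla(\zeta\circ u)\cdot\rho^2\nabla u=-3\int\zeta(u)\rho^2\ell .$$
There is no boundary term, because a cutoff at radius $r$ produces an error of at most $C\|\rho\|_{L^4(|x|>r)}^3$. So $F$ has an absolutely continuous, compactly supported representative, with $F'=3\int_{\Sigma_s}\rho\ell$. Where $F>0$, the Cauchy–Schwarz inequality gives
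$$\int_{\Sigma_s}\frac{\ell^2}\rho\ge\frac{F'^2}{9F}=2\pi^2zz'^2 .\tag{16}$$

Let $z_0=\max z$. We have
$$zz'^2+4z\ge4z|z'|\sqrt{1-z^2/z_0^2}+4z^3/z_0^2 .$$
The function $z$ rises from $0$ to $z_0$ and returns to $0$. So (14)–(16) and the coarea formula yield
$$\int|\Delta u|^2\ge2\pi^2\int_{\{z>0\}}(zz'^2+4z)\,ds\ge\frac{16\pi^2}3z_0^2+\frac4{z_0^2}\int\rho^4\ge\frac{16\pi}{\sqrt3}\Big(\int\rho^4\Big)^{1/2}.$$
This is (1).

**Equality.** Suppose equality holds. Then $A^\circ=0$, and (15) and (16) are equalities for a.e. $s$ with $F(s)>0$. Fix such a regular value $s_0\ne0$.

The hypersurface $\Sigma_{s_0}$ is connected and umbilic, hence a round sphere. On a round sphere Lemma 5 is the classical sharp Sobolev inequality. Its equality case says that the metric induced on $\Sigma_{s_0}$ by $\rho^2dx^2$ is round. This metric has volume $F(s_0)$, so it is isometric to $z(s_0)^2g_{\mathbb S^3}$.

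Near $\Sigma_{s_0}$, the flow of $\nabla u/\rho^2$ puts the metric $\rho^2dx^2$ in the form $ds^2+g_s$. Since $A^\circ=0$, we have $\partial_sg_s=2\rho^{-2}\ell\,g_s$. Equality in (16) gives $\ell=(z'/z)\rho^2$. Hence
$$\rho^2dx^2=ds^2+z(s)^2g_{\mathbb S^3}=z^2(dt^2+g_{\mathbb S^3}),\qquad dt=ds/z .$$
So a neighbourhood of $\Sigma_{s_0}$ is conformally equivalent to an annulus, with the level sets going to spheres centred at the origin. By Liouville's theorem the equivalence is a Möbius map $\Phi$.

The optimizer $u\circ\Phi^{-1}$ is radial on the annulus and analytic away from at most one point. It is therefore radial everywhere. By (2), it equals $C\arctan(b|x|^2)$ up to an additive constant. The Möbius images of these functions are exactly the functions listed in (b), and all of them are optimizers by invariance. $\square$

## 7. Symmetry breaking: proof of Theorem 1(c)

**The case $d=3$.** Take $u=x_1(1+|x|^2)^{-3/2}$ and put $y=|x|^2/(1+|x|^2)$. Then
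$$\Delta u=-15x_1(1+|x|^2)^{-7/2},\qquad|\nabla u|^2=(1-y)^3\big[1-\omega_1^2(6y-9y^2)\big].$$
Beta integrals give
$$\int|\Delta u|^2=\frac{525\pi^2}{512},\qquad\int\frac{|\nabla u|^2}{|x|^2}=\frac{41\pi^2}{64}>\frac49\int|\Delta u|^2 .$$
The measure $(1-y)^9dx$ has mass $429\pi^2/16384$, and the square bracket has mean $19/24$ with respect to it. By Jensen's inequality,
$$\|\nabla u\|_6^2\ge\frac{19}{24}\Big(\frac{429\pi^2}{16384}\Big)^{1/3}>\frac12 .$$
Hence $\int|\Delta u|^2<21\|\nabla u\|_6^2$, whereas $K_3=23.7\ldots$. For every $0\le\mu<9/4$ we conclude that
$$Q_\mu(u)\le\sigma^2\int|\Delta u|^2<\sigma^{4/3}K_3\|\nabla u\|_6^2 .$$

**The case $d=4$, $0<\mu<4$.** Here $\gamma=0$. Put $\Lambda=4-\mu$. Let $u_0$ be the radial optimizer with $\partial_tu_0=f=\sqrt{2\Lambda}\operatorname{sech}(\sqrt\Lambda\,t)$. Since $-f''+\Lambda f=f^3$, we have $Q_\mu(u_0)=\int|\nabla u_0|^4$.

Take $u=u_0+\delta\,\eta(t)Y_1(\omega)$, where $Y_1$ is a normalized spherical harmonic of degree one, with eigenvalue $3$. By (4), the left side of (1) minus the right side equals $\delta^2I_\Lambda(\eta)+o(\delta^2)$, where
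$$I_\Lambda(\eta)=\int\Big[\eta''^2+(6+\Lambda)\eta'^2+3(\Lambda-1)\eta^2-3f^2(\eta'^2+\eta^2)\Big]dt .$$
Choose $\eta(t)=\zeta(\sqrt\Lambda\,t)$ with $\zeta(s)=\cosh(s/2)/\cosh s$. Then
$$\sqrt\Lambda\,I_\Lambda(\eta)=J_2\Lambda^2+J_1\Lambda-3\int\zeta^2,\qquad J_2=\int\big(\zeta''^2+\zeta'^2-6\operatorname{sech}^2(s)\,\zeta'^2\big)ds,$$
where $J_1$ is also independent of $\Lambda$. This polynomial in $\Lambda$ has three properties.

- It is negative at $\Lambda=0$.
- It is convex. The operator $-\partial_s^2+1-6\operatorname{sech}^2s$ annihilates $\operatorname{sech}s\tanh s$, which is positive for $s>0$. So the operator is nonnegative on odd functions. Since $\zeta'$ is odd, $J_2\ge0$.
- It vanishes at $\Lambda=4$. For that value, differentiating (10) in $x_1$ shows that $e^{-t}f$ lies in the kernel of the form $I_4$. By the symmetry $t\mapsto-t$, so does $e^tf$. Our $\eta$ is a multiple of their sum.

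Therefore $I_\Lambda(\eta)<0$ for $0<\Lambda<4$, and (1) fails for small $\delta\neq0$. $\square$
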